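# Wild monodromy of all the Painlevé equations: rationality and density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klimeš computed the action of the nonlinear Stokes maps and the exponential torus of Painlevé V on its wild character variety. We compute these actions for Painlevé I, II, III($D_6$), III($D_7$), III($D_8$), IV and V, at every saddle-node at infinity and for all parameter values. They are explicit birational maps of cluster type, as predicted by Ramis's rationality conjecture. We deduce that the Galois groupoid of each of these equations is maximal for every value of the parameters.

## 1. Introduction

### 1.1 Known results

The Painlevé equations I–V have an irregular singularity at $t=\infty$, where the foliation has finitely many saddle-nodes. Sectorial normalization at a saddle-node gives nonlinear Stokes maps and exponential tori. Together with the monodromy, these generate the *wild monodromy pseudogroup*. Ramis's rationality conjecture (see [PR2], and [PR1] for the general program) predicts that the Riemann–Hilbert map turns these local, transcendental maps into birational maps of the wild character variety.

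- For Painlevé V, Klimeš [K] proved this with explicit formulas, at one saddle-node, by confluence from Painlevé VI. Paul and Ramis [PR2] identified his dynamics with a canonical dynamics in cluster coordinates, and proposed extending the picture to the other equations.
- For Painlevé I, and for Painlevé II with zero parameter, Stokes automorphisms of two-parameter transseries have been computed by resurgence and exact WKB methods [BSSV, SV, IM, IT]. Cluster transformations appear there, in part under analytic assumptions. There is also a large literature of connection formulas, for example [FIKN, Sh].
- The Galois groupoid of Malgrange is known to be maximal for Painlevé I [C], for Painlevé VI outside the Picard case [CL], and for special parameter values such as Painlevé II with zero parameter [CW]. Casale and Davy [CD] proved maximality for each of the six families when the parameters avoid a countable union of proper subvarieties.

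### 1.2 The equations

Write $\dot f=df/dt$ for I, II, IV, and $\dot f=t\,df/dt$ for V, $D_6$, $D_7$, $D_8$. Consider
$$\dot q=\partial_pH,\qquad \dot p=-\partial_qH,\qquad H=\sigma(q)p^2+2\vartheta(q)p-U(q,t),\tag{1}$$
with the data of Table 1. The parameters $a,b,b'\in\mathbb C$ are arbitrary. The last two columns are used later.

**Table 1.**

| | $\sigma(z)$ | $\vartheta(z)$ | $U(z,t)$ | $\alpha,\ \beta$ | $n$ (and $n'$) |
|---|---|---|---|---|---|
| I | $1$ | $0$ | $z^3+tz$ | $1/2,\ 5/4$ | $5$ |
| II | $1$ | $0$ | $(z^2+t)^2+az$ | $1/2,\ 3/2$ | $6$ |
| IV | $z$ | $b$ | $z(z+t)^2+az$ | $1,\ 2$ | $4$ |
| V | $z^2-1$ | $bz+b'$ | $t^2(z^2-1)+atz$ | $0,\ 1$ | $2$ |
| $D_6$ | $z^2$ | $0$ | $t^2z^2+atz+b/z+1/z^2$ | $-1/2,\ 1/2$ | $2,\ 2$ |
| $D_7$ | $z^2$ | $0$ | $tz+b/z+1/z^2$ | $-1/3,\ 1/3$ | $1,\ 2$ |
| $D_8$ | $z^2$ | $0$ | $tz+1/z$ | $-1/2,\ 1/4$ | $1,\ 1$ |

Eliminating $p$ gives $\ddot q=\frac{\sigma'}{2\sigma}\dot q^2+2\sigma\,(U+\vartheta^2/\sigma)'$. Up to rescaling these are the standard Painlevé equations, with III in the form III′. For V the standard unknown is $(q+1)/(q-1)$.

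Let $\mathcal S$ be the wild character variety. It is an irreducible affine cubic surface [PS].

The seven equations have 23 saddle-nodes in all, listed in Section 3. Each has a sequence of normalizing sectors indexed by $l\in\mathbb Z$. The $l$-th sector carries a canonical family of solutions parametrized by
$$c=(c_1,c_2)\in D=\{|c_1c_2|<1\}.$$
Put $h=c_1c_2$, and let $\mathrm{RH}_l:D\to\mathcal S$ send $c$ to the monodromy data of the corresponding solution. As in [K]:

- the *exponential torus* acts by $T_\lambda c=(\lambda c_1,\lambda^{-1}c_2)$;
- the *Stokes map* sends the solution with parameter $c$ in sector $l$ to the solution with parameter $c$ in sector $l+1$.

### 1.3 New results

Define polynomials $E_k(y)$, $k\in\mathbb Z$, by Table 2. Here $\nu_j=\nu_0^{(-1)^j}$ and $\nu'_j=(\nu'_0)^{(-1)^j}$ are the formal monodromy multipliers defined in (4) below. Also $\tau_0=2\cos 2\pi b$ and $\tau_\pm=2\cos\pi\vartheta(\pm1)$.

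**Table 2.**

| | $E_k(y)$ |
|---|---|
| I, all $k$; II, IV, V, $k$ odd | $1+y$ |
| II, $k=2j$ | $(1+y)(1-\nu_jy)$ |
| IV, $k=2j$ | $(1+y)(1+\tau_0\nu_jy+\nu_j^2y^2)$ |
| V, $k=2j$ | $(1-\tau_+y+y^2)(1+\tau_-\nu_jy+\nu_j^2y^2)$ |
| $D_6$ | $\nu_k(y-1)(\nu_ky-\nu'_1)$ |
| $D_7$ | $(\nu'_k)^2\,y(y-1)$ |
| $D_8$ | $y^2-1$ |

**Theorem A.** *Fix any of the seven equations and any parameter values. There are regular functions $y_k$ on $\mathcal S$, $k\in\mathbb Z$, with*
$$y_{k-1}y_{k+1}=E_k(y_k),\tag{2}$$
*and each pair $(y_k,y_{k+1})$ is a birational coordinate system. For every saddle-node there are indices $k=k(l)$, with $k(l+1)=k(l)+2$ (or $k(l)+3$ for $D_7$), such that the following hold.*

1. *$y_k\circ\mathrm{RH}_l=r\,e^{\pm2\pi ih}$, where $r$ is a nonzero root of $E_k$. For $D_8$ the exponent is $\pm\pi ih$.*
2. *(Torus.) $\mathrm{RH}_l$ intertwines $T_\lambda$ with the birational map*
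$$(y_k,y_{k+1})\mapsto(y_k,\lambda^{\epsilon}y_{k+1}),\qquad\epsilon=(-1)^{l+1}.$$
3. *(Stokes map.) $\mathrm{RH}_{l+1}=S_k\circ\mathrm{RH}_l$, where $S_k$ is the birational map*
$$(y_k,y_{k+1})\mapsto\Big(y_k\,\frac{E_{k+1}(y_{k+1})}{E_{k+1}(0)},\ y_{k+1}\Big).$$
*For $D_7$, $S_k$ is given instead by $(y_{k+2},y_{k+3})\circ S_k=\big(-(\nu'_{k+1})^2y_{k+1}/y_k,\ 1/y_k\big)$.*
4. *At fixed $t$, $d\log y_k\wedge d\log y_{k+1}=\pm2\pi i\,dq\wedge dp$. For $D_8$ the constant is $\pm\pi i$.*
5. *The monodromy and the formal monodromy act birationally on $\mathcal S$.*

Statement 2 remains valid, as an identity on $D$, when $\lambda$ is a nonvanishing function of $h$. This describes the infinite-dimensional torus of [K].

For $D_8$ we use the double cover on which $\sqrt q$ is defined. All the maps commute with the deck involution $y_k\mapsto-y_k$, so they descend to the quotient.

Let $X=\partial_t+\cdots$ be the rational vector field of (1). Let $\mathrm{Vol}$ be the groupoid of invertible formal maps preserving $X$, $dt$ and $dt\wedge dq\wedge dp$. It contains the Galois groupoid $\mathrm{Gal}(X)$.

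**Theorem B.** *For each of the seven equations and all parameter values:*

1. *For every $N$, at a generic point of $\mathcal S$, the Lie algebra generated by the infinitesimal generators of four of the tori contains the $N$-jet of every Hamiltonian vector field.*
2. *$\mathrm{Gal}(X)=\mathrm{Vol}$.*

The case treated in [K] belongs to row Vb of Table 3 below. There, three consecutive $y$'s play the role of Klimeš's $\tilde X_0$, $\tilde X_0\tilde X_\infty-\tilde e_1$ and $\tilde X_\infty$.

The new results are statements 2, 3 and 5 of Theorem A for all equations and saddle-nodes, and Theorem B without any genericity assumption. Statements 1 and 4 are classical in many cases, and cluster structures on these surfaces are known [CMR, PR2]. We prove the versions we need.

The proof uses no confluence and no special functions. Wronskians of subdominant solutions are estimated by WKB, in the manner of [Si, GMN]. A crude upper bound and Cauchy's inequalities then show that they are exact eigenfunctions of the torus. Finally, two adjacent tori determine the Stokes map between them.

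We write $f\doteq g$ if $f=Cg$ with a nonzero constant $C$ independent of $(t,q,p)$.

## 2. The functions $y_k$

### 2.1 A Lax pair

Put
$$P=\sigma(q)p+\vartheta(q),\qquad R(z)=\vartheta(z)^2+\sigma(z)\big(U(z,t)+H\big).$$
Then $R=R_4z^4+R_3z^3+\cdots$ is a polynomial and $R(q)=P^2$. Define polynomials
$$W(z)=\frac{R(z)-R(q)}{z-q},\qquad W_1(z)=\frac{W(z)-W(q)}{z-q}.$$
We use the usual isomonodromic systems [JM, PS], written in Jacobi–Mumford form:
$$\sigma\,\partial_zY=LY,\quad\dot Y=BY,\qquad L=\begin{pmatrix}P&z-q\\ W&-P\end{pmatrix},\quad B=\begin{pmatrix}0&1\\ W_1&0\end{pmatrix}.\tag{3}$$

We check compatibility. Equation (1) gives
$$\dot q=2P,\qquad \dot P=R'(q),\qquad \dot R(z)=\sigma(z)\big(\dot U(z)-\dot U(q)\big),$$
where the dot on $U$ acts on the explicit $t$ only. In every row of Table 1, $\dot U(z)-2R_4z^2-R_3z$ is independent of $z$. Since $\partial_zW_1=2R_4(z+q)+R_3$, we get $\dot R=(z-q)\sigma\,\partial_zW_1$, and hence $\dot W=2PW_1+\sigma\,\partial_zW_1$. The formulas for $\dot q,\dot P,\dot W$ are the entries of $\dot L-\sigma\,\partial_zB=BL-LB$.

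Let $\mathcal P$ be the space of points $(t,q,p)$ with $t$ on the Riemann surface of the logarithm. For $D_6,D_7,D_8$ we require $q\ne0$ and include a value of $\sqrt q$. The manifold $\mathcal P$ is connected.

### 2.2 Subdominant solutions

For two solutions of the $z$-equation, the *bracket* $[\psi,\chi]=\det(\psi,\chi)$ is independent of $z$.

The point $z=\infty$ is irregular, with $n$ sectors of decay. On the universal cover of a punctured neighbourhood of $\infty$, let $\psi_j$ be the solution that decays along the ray

- $\arg z=2\pi j/n$, for I, II, IV;
- $\arg(tz)=2\pi j/n$, for the other equations.

We normalize its first component to be asymptotic to
$$C_j\,G\,e^{-\xi},\qquad G=(z-q)^{1/2}R^{-1/4},\qquad \xi=\int\frac{\sqrt R}{\sigma}\,dz.$$
Here $C_j$ is a constant, and the expansion of $\xi$ in powers of $z^{1/2}$ and $\log z$ has no constant term. Classically, these solutions exist and are holomorphic on $\mathcal P$.

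Consecutive brackets are nonzero constants. The coefficient of $\log z$ in $\xi$ depends only on the parameters. With $(M\psi)(z)=\psi(e^{-2\pi i}z)$, we can therefore choose the $C_j$ so that
$$[\psi_j,\psi_{j+1}]=1,\qquad\psi_{j+n}=\nu_jM\psi_j,\tag{4}$$
with constants $\nu_j$. Necessarily $\nu_j\nu_{j+1}=1$.

Consider the rescaling $\psi_j\mapsto\mu^{(-1)^j}\psi_j$. If $n$ is odd, we use it once to make $\nu_j=1$. If $n$ is even, it preserves (4), and we call it a *gauge change*.

We define a second sequence $\chi_j$ with $[\chi_j,\chi_{j+1}]=1$.

- For I, II, IV, put $\chi_j=\psi_{j+3}$.
- For V, regard solutions as germs on $\{z>1,\ \arg z=0\}$. Put $\chi_j=M_+\psi_{j+1}$, where $M_+$ is counterclockwise continuation around $z=1$. Then $\operatorname{tr}M_+=\tau_+$. The operator $M_+M$ is a continuation around $z=-1$, with trace $\tau_-$.
- For $D_6,D_7,D_8$, let $\chi_j$ be the solution decaying at the irregular point $z=0$ along $\arg z=2\pi j/n'$. It is normalized in the same way, with multipliers $\nu'_j$ and, if $n'$ is even, its own gauge changes.

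Put $m_{ij}=[\psi_i,\chi_j]$. The Plücker identity gives
$$m_{ij}m_{i+1,j+1}-m_{i,j+1}m_{i+1,j}=1.\tag{5}$$

Call a product of brackets of $\psi$'s and $\chi$'s *balanced* if it is invariant under gauge changes. Let $\mathcal A$ be the algebra spanned by the balanced products. The brackets are the Stokes multipliers and the entries of the connection and monodromy matrices. So $\mathcal A$ is the pull-back of $\mathbb C[\mathcal S]$ to $\mathcal P$.

The elements of $\mathcal A$ are first integrals of (1). Indeed, $\dot\psi_j-B\psi_j$ is a decaying solution, so it equals $\ell_j\psi_j$ for some function $\ell_j$. By (4), $\ell_{j+1}=-\ell_j$ and $\ell_{j+n}=\ell_j$. The same holds at $z=0$ in the three $D$ cases. Hence the brackets evolve by gauge changes.

### 2.3 Exchange relations

Define elements of $\mathcal A$ by
$$\begin{aligned}
&\text{I, II, IV, V:}&&y_{2j}=m_{jj},\qquad y_{2j+1}=m_{j,j+1}m_{j+1,j};\\
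&D_6:&&y_k=m_{k,0}\,m_{k+1,1};\\
&D_7:&&y_k=m_{0,-k}\,m_{1,1-k};\\
&D_8:&&y_k=m_{k,0}.
\end{aligned}$$
In the three $D$ cases, $m_{i+n,j+n'}=\nu_i\nu'_jm_{ij}$. Consequently
$$m_{ij}m_{i+1,j+1}\doteq y_{i-j}\ \ (D_6),\qquad \doteq y_{2i-j}\ \ (D_7),\qquad =y_{i-j}^2\ \ (D_8).\tag{6}$$

**Lemma 1.** *The relations (2) hold.*

*Proof.* For I, II, IV, V, identity (5) gives $y_{2j}y_{2j+2}=1+y_{2j+1}$ and
$$y_{2j-1}y_{2j+1}=(m_{j,j-1}m_{j+1,j})(m_{j-1,j}m_{j,j+1})=(1+m_{j+1,j-1}y_{2j})(1+m_{j-1,j+1}y_{2j}).$$
For any operator $K$ we have $\operatorname{tr}K=[\psi_{i},K\psi_{i+1}]-[\psi_{i+1},K\psi_{i}]$.

For I, II, IV we have $m_{j+1,j-1}=1$. For V, taking $K=M_+$ gives $m_{j+1,j-1}=y_{2j}-\tau_+$.

For I and II, $M$ is the identity, so $m_{j-1,j+1}$ equals $0$ and $-\nu_j$ respectively. For IV and V, take $K=M$ and $K=M_+M$ respectively. Then (4) gives $m_{j-1,j+1}=\nu_j(\operatorname{tr}K+\nu_jy_{2j})$.

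For $D_6$,
$$y_{k-1}y_{k+1}=(m_{k,1}m_{k+1,0})\cdot\nu_k\nu_1'(m_{k+1,2}m_{k+2,1})=(y_k-1)\,\nu_k\nu'_1(\nu_k\nu'_0y_k-1).$$
For $D_7$, with $j=-k$,
$$y_{k-1}y_{k+1}=(m_{0,j+1}m_{1,j})(m_{1,j+2}m_{0,j-1})=(y_k-1)(\nu'_k)^2y_k.$$
For $D_8$ we have $m_{ij}=y_{i-j}$, and (2) is (5). ∎

For I we also have $m_{j,j+1}=-1$ and $y_{2j}=y_{2j+5}$.

**Lemma 2.** *If no $y_k$ is constant, the fraction field of $\mathcal A$ is $\mathbb K=\mathbb C(y_k,y_{k+1})$, for every $k$.*

*Proof.* By (2), $\mathbb K$ contains all the $y$'s. Near a generic point, make a gauge change so that $m_{10}=1$ for II, IV, V, so that $m_{00}=m_{10}=1$ for $D_6$, and so that $m_{00}=1$ for $D_7$. This does not affect $\mathcal A$.

Now $m_{ij}\in\mathbb K^*$ whenever $|i-j|\le1$. For I, II, IV, V this follows by induction, because $m_{jj}$, $m_{j,j+1}m_{j+1,j}$ and $m_{j,j-1}m_{j+1,j}$ lie in $\mathbb K^*$. For $D_6$ and $D_7$ it follows from (5), (6) and $m_{i+n,j+n'}\doteq m_{ij}$. For $D_8$ it is immediate.

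By (4), $\psi_{i-1}+\psi_{i+1}$ is a multiple of $\psi_i$. The coefficient is $(m_{i-1,i}+m_{i+1,i})/m_{ii}\in\mathbb K$. The same holds for the $\chi_j$. So every bracket lies in $\mathbb K$. ∎

## 3. Saddle-nodes and sectorial charts

### 3.1 Boutroux coordinates

Let $H_0$ be $H$ with $a=b=b'=0$. The saddle-nodes correspond to the critical points $(q_*(t),p_*(t))$ of $H_0$. In the order of Table 1 there are $2,3,4,5,4,3,2$ of them. One has $p_*=0$, unless $\sigma(q_*)=0$, in which case $p_*=\pm t$.

Let $R_*$ be the polynomial $R$ at a critical point, with zero parameters. It has a double root at $q_*$. The linearized Hamiltonian field of $H_0$ has eigenvalues $\pm\sqrt{2R_*''(q_*)}$.

Define $x=\mathrm{const}\cdot t^\beta$ by $\dot x^2=2R_*''(q_*)$, and define $\rho=\mathrm{const}\cdot t^\alpha$ by Table 3. Put $z=\rho\zeta$ and $q_*=\rho\zeta_*$. Differentiation shows that
$$\frac{\sqrt{R_*}}{\sigma}\,dz=\pm x\,d\phi(\zeta),$$
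with $\phi$ as in the table. As $\rho$ runs over its determinations, the table covers all the critical points.

**Table 3.**

| Row | $\rho$ | $R_*$ | $\zeta_*$ | $\phi$ |
|---|---|---|---|---|
| I | $t=-3\rho^2$ | $(z-\rho)^2(z+2\rho)$ | $1$ | $4\phi^2=(\zeta+2)^3(\zeta-3)^2/108$ |
| IIa | $2t=-\rho^2$ | $z^2(z^2-\rho^2)$ | $0$ | $4\phi^2=(1-\zeta^2)^3$ |
| IVa | $t=-3\rho$ | $z(z-\rho)^2(z-4\rho)$ | $1$ | $4\phi^2=\zeta(4-\zeta)^3/27$ |
| Va | $\rho=1$ | $t^2z^2(z^2-1)$ | $0$ | $4\phi^2=1-\zeta^2$ |
| IIb | $t=-\rho^2$ | $(z^2-\rho^2)^2$ | $\pm1$ | $\phi=(\zeta^3-3\zeta)/8$ |
| IVb | $t=-\rho$ | $z^2(z-\rho)^2$ | $0,\ 1$ | $\phi=(\zeta-1)^2/2-1/4$ |
| Vb | $\rho=1$ | $t^2(z^2-1)^2$ | $\pm1$ | $\phi=\zeta/4$ |
| $D_6$ | $t^2\rho^4=1$ | $(\zeta^2-1)^2$ | $1$ | $\phi=(\zeta+1/\zeta)/8$ |
| $D_7$ | $t\rho^3=2$ | $(\zeta-1)^2(2\zeta+1)$ | $1$ | $4\phi^2=(2\zeta+1)^3/(27\zeta^2)$ |
| $D_8$ | $t\rho^2=1$ | $z(\zeta-1)^2$ | $1$ | $4\phi^2=(\zeta+1)^2/(4\zeta)$ |

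With $d=\deg\sigma$, set
$$q=\rho\tilde q,\quad p=\frac{x\tilde p}{\rho},\quad P=x\rho^{d-1}\tilde P,\quad H=x^2\rho^{d-2}\tilde H,\quad R(z)=x^2\rho^{2d-2}\tilde R(\zeta).$$
Near the critical point, the scaled quantities are holomorphic in $(\tilde q,\tilde p,1/x)$. The difference $\tilde R-\tilde H\sigma(\zeta)$ depends only on $\zeta$ and $1/x$. A star denotes the value at the critical point with $1/x=0$. In particular $\tilde P_*=0$.

Equation (1) becomes
$$\frac{d\tilde q}{dx}=\kappa\,\partial_{\tilde p}\tilde H-\frac\alpha\beta\,\frac{\tilde q}{x},\qquad\frac{d\tilde p}{dx}=-\kappa\,\partial_{\tilde q}\tilde H-\Big(1-\frac\alpha\beta\Big)\frac{\tilde p}{x},$$
where $\kappa=x\rho^{d-2}/\dot x$ is a constant satisfying $2\kappa^2\tilde R_*''(\zeta_*)=1$.

Make a unimodular affine change of $(\tilde q,\tilde p)$, followed by a translation by a multiple of $1/x$. We obtain coordinates $w=(w_1,w_2)$ in which
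$$\frac{dw}{dx}=\operatorname{diag}(1,-1)\,w+O(|w|^2+|x|^{-2}),\tag{7}$$
$$\kappa(\tilde H-\tilde H_*)=w_1w_2+\frac{\mathrm{const}}x+O\big(|w|^3+|w/x|+|x|^{-2}\big).\tag{8}$$
At fixed $t$, $dq\wedge dp=x\,dw_1\wedge dw_2$.

### 3.2 Normalization

System (7) is holomorphic in $(w,1/x)$ and has divergence $-1/x$. At $1/x=0$ it is Hamiltonian with a Morse critical point, so it is orbitally linearizable. In Bittmann's terminology it is a div-integrable doubly-resonant saddle-node of residue $1$. This holds for all parameter values. His sectorial normalization theorem then reads as follows.

**Theorem (Bittmann [B]).** *There are $a_0\in\mathbb C$, a convergent series $\gamma$ with $\gamma(0)=0$, and a formal map $u=\hat\Phi(w,1/x)$ tangent to the identity, conjugating (7) to*
$$\frac{du_{1,2}}{dx}=\Big(\pm\big(1+\frac{a_0}x+\gamma(u_1u_2)\big)-\frac1{2x}\Big)u_{1,2}.\tag{9}$$
*Let $\theta_l=\pi/2+l\pi$. For $|\arg x-\theta_l|<7\pi/8$, with $|x|$ large and $w$ small, there is a unique holomorphic conjugacy*
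$$u=\Phi_l(w,x)=w+O(|w|^2+|x|^{-2}).$$
*Each Taylor coefficient of $\hat\Phi$ in $w$ is a 1-summable series in $1/x$, whose sum is the corresponding coefficient of $\Phi_l$.*

The solutions of (9) are
$$u=x^{-1/2}(c_1e^{s},c_2e^{-s}),\qquad s=s(x,h)=x+\big(a_0+\gamma'(0)h\big)\log x+O(1/x),$$
where $\partial_xs=1+a_0/x+\gamma(h/x)$ and $h=c_1c_2=xu_1u_2$.

Fix $s_0$ large and put
$$V_l=\{s:\ (-1)^l\operatorname{Im}s>s_0-|\operatorname{Re}s|\},\qquad|\arg s-\theta_l|<3\pi/4.$$
For $|h|<1$ we can use $s\in V_l$ as the time, with $x=s+O(\log|s|)$. For $c\in D$, the set
$$\{s\in V_l:\ |c_1e^s|<2,\ |c_2e^{-s}|<2\}\tag{10}$$
is connected and contains vertical half-lines. On it, $w=\Phi_l^{-1}(u)$ is a solution of (7) with
$$w=O(|x|^{-1/2}),\qquad xw_1w_2=h+O(|x|^{-1/2}).\tag{11}$$

This is the canonical family of Section 1.2. It fills an open subset of $\mathcal P$. For $F\in\mathcal A$, let $F^l(c)$ be the value of $F$ on this solution. The function $F^l$ is holomorphic on $D$.

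The Jacobian $\det\partial_w\Phi_l$ is a first integral, because (7) and (9) have the same divergence. By Cauchy's estimates it tends to $1$ along these solutions. Hence
$$\det\partial_w\Phi_l=1,\qquad dq\wedge dp=dc_1\wedge dc_2.\tag{12}$$

**Lemma 3.** *Fix $c$ in the open unit bidisc. Let $s\to\infty$ along $\arg s=(l+1)\pi$, and put $\lambda=e^{-s}$. There are points $c'=c+o(1)$ such that $F^l(T_\lambda c)=F^{l+1}(T_\lambda c')$ for all $F\in\mathcal A$.*

*Proof.* At time $s$, the solution with parameter $T_\lambda c$ in sector $l$ has $u=x^{-1/2}c$. In the normal coordinates of sector $l+1$, the same point is $u'=u+O(1/x)$. So $h'=h+O(|x|^{-1/2})$ and $s'=s(x,h')=s+o(1)$. Its parameter in sector $l+1$ is
$$x^{1/2}(u_1'e^{-s'},u_2'e^{s'})=T_\lambda(c+o(1)),$$
and $s'$ lies in the corresponding set (10). ∎

## 4. WKB estimates

Fix a saddle-node and an integer $l$. All estimates in this section are uniform as
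$$x\to\infty,\qquad|\arg x-\theta_l|\le\pi/4,\qquad w\to0.\tag{13}$$

The poles of the rational function $\phi^2$ are the irregular singular points of (3). Let $\Gamma=\{\zeta:\phi(\zeta)\in\mathbb R\}$. This is a graph. Its *vertices* are the roots of $\tilde R_*$ that are not poles of $\phi^2$. They include the Fuchsian singular points of (3). We call the double roots *nodes*.

A *face* is a component of the complement of $\overline\Gamma$. A *corner* at a vertex is a component of a small disc around it with $\Gamma$ removed.

All critical values of $\phi^2$ lie in $[0,\infty]$. So on each face $\Pi$, one branch $\phi_\Pi$ of $\pm\phi$ is a biholomorphism onto the half-plane $\operatorname{Re}(e^{i\theta_l}\phi)>0$. The branches on the two sides of an edge are opposite.

Each face ends in one sector of decay at an irregular point. So it carries a normalized subdominant solution, defined up to the constant factors in (4). The bracket across an edge that ends at an irregular point is a nonzero constant.

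Let $\phi^0_\Pi$ be the constant term of $\phi_\Pi$ at the irregular point. It vanishes if the number of sectors there is odd, and alternates in sign with the sector otherwise. Therefore the constants $\phi^0_\Pi$ cancel in every balanced product.

**Lemma 4.** *Fix a point $\zeta$ of a face $\Pi$, or of one of its open boundary edges. The first component $f$ of the solution carried by $\Pi$ satisfies, at $z=\rho\zeta$,*
$$f\doteq G\,e^{-\xi}(1+o(1)),\qquad\sigma\,\partial_zf=-\sqrt R\,f\,(1+o(1)),\qquad\xi=x\big(\phi_\Pi(\zeta)-\phi^0_\Pi\big)+o(|x|).$$

*Proof.* Put $\mathcal D=\sigma\partial_z$. From (3),
$$\mathcal D^2f=Rf+\frac{\sigma}{z-q}(\mathcal Df-Pf).$$
Substituting $f=GF$ gives $F_{\xi\xi}=(1+\varpi)F$, where
$$\varpi\,d\xi=-\Big(\frac{\mathcal D^2G}{G}-\frac{\sigma}{z-q}\frac{\mathcal DG}{G}\Big)\frac{dz}{\sigma\sqrt R}-\frac{P\,dz}{(z-q)\sqrt R}.$$

Follow the ray $\phi_\Pi\in\phi_\Pi(\zeta)+e^{-i\theta_l}[0,\infty)$ to the irregular point. It stays away from the vertices, and hence from $\tilde q$. On it $\tilde R/\tilde R_*\to1$ uniformly, so $\operatorname{Re}\xi$ increases to $+\infty$.

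On compact parts of the ray, $\varpi\,d\xi=O(|x|^{-1}+|\tilde P|)\,d\zeta$. Near its end,
$$\varpi\,d\xi=\Big(O(1/x)\,\frac{\sigma(\zeta)}{\zeta^2}-\frac{\tilde P}{\zeta-\tilde q}\Big)\frac{d\zeta}{\sqrt{\tilde R}}.$$
The coefficients of $1/x$ and $\tilde P$ here are $O(|\zeta|^{-3/2})$ at $\infty$ and $O(|\zeta|^{-1/2})$ at $0$. Since $\tilde P\to0$, we get $\int|\varpi\,d\xi|\to0$.

The Liouville–Green theorem [O, Ch. 6, §11] applies to such a path. For the solution with $e^\xi F\to1$, it bounds $|e^\xi F-1|$ and $|e^\xi F_\xi+1|$ by $\exp(\int|\varpi\,d\xi|)-1$. Since also $\mathcal DG/G=\sqrt R\cdot O(1/x)$, the first two claims follow.

For the third, $\xi/x$ is the primitive of $\sqrt{\tilde R}\,d\zeta/\sigma(\zeta)$ without constant term, up to $O(\log|x|/|x|)$. That primitive depends continuously on the coefficients of $\tilde R$. ∎

The bracket of solutions with first components $f,\bar f$ is $(f\mathcal D\bar f-\bar f\mathcal Df)/(z-q)$. So the bracket across an edge satisfies
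$$[\psi,\bar\psi]\doteq e^{-\xi-\bar\xi}(1+o(1)),\tag{14}$$
where bars refer to the other side, and the right side is evaluated at any fixed point of the edge.

The node $\zeta_*$ has four edges, or two if it is a Fuchsian point. Let $b_1,b_2,\dots$ be the brackets across them, in cyclic order. Put $\Lambda=b_1b_3/(b_2b_4)$ or $\Lambda=b_1/b_2$ accordingly.

**Proposition 5.** *Fix $c\in D$, and let $s\to\infty$ vertically in (10). Then $\Lambda\to Ce^{\pm2\pi ih}$, where $C\neq0$ and the sign are independent of $c$.*

*Proof.* Evaluate (14) at the points where a small fixed circle around $\zeta_*$ meets the edges. Each corner contributes the integral of $d\xi$ along its arc. The exponents in $\Lambda$ alternate, and so do the branches of $\sqrt R$. Therefore
$$\Lambda\doteq e^{\pm xI}(1+o(1)),\qquad I(\tilde H,1/x)=\oint\frac{\sqrt{\tilde R}}{\sigma(\zeta)}\,d\zeta.$$
The function $I$ is holomorphic near $(\tilde H_*,0)$. At that point $I=\pm\oint d\phi=0$, and
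$$\partial_{\tilde H}I=\oint\frac{d\zeta}{2\sqrt{\tilde R_*}}=\frac{\pm2\pi i}{\sqrt{2\tilde R_*''(\zeta_*)}}=\pm2\pi i\kappa.$$
By (8) and (11), $xI=\pm2\pi ih+\mathrm{const}+o(1)$. ∎

A *bracket at a node* $v$ is the bracket of the solutions in two corners at $v$, compared along a fixed homotopy class of paths in a small punctured disc around $v$. The two corners may coincide. The *weight* of this bracket is the sum of the values at $v$ of the branches $\phi_\Pi$ in the two corners. A bracket across an edge is given weight $0$.

**Proposition 6.** *Let $F\in\mathcal A$ be a constant multiple of a balanced product of brackets at nodes and across edges, with total weight $\epsilon$. Then $F^l(T_\lambda c)=\lambda^\epsilon F^l(c)$.*

*Proof.* After conjugation by a diagonal matrix of powers of $t$, the $z$-equation reads $\partial_\zeta Y=xAY$. Away from the singular points,
$$A\to A_*=\frac1{\sigma(\zeta)}\begin{pmatrix}0&\zeta-\zeta_*\\ \tilde R_*/(\zeta-\zeta_*)&0\end{pmatrix}.$$
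The product of the off-diagonal entries is $(\phi')^2$, which is bounded near any node $v$. So on the circle $|\zeta-v|=\delta$, a constant diagonal conjugation makes $A_*$ bounded independently of $\delta$.

By Gronwall's inequality, transport along an arc of this circle with bounded winding has norm $O_\delta(e^{C\delta|x|})$, with $C$ independent of $\delta$. Apply Lemma 4 at the ends of the arc, and then let $\delta\to0$. Use (14) for the brackets across edges. The constants $\phi^0_\Pi$ cancel, and we obtain, in the regime (13),
$$|F|\le\exp\big(-\epsilon\operatorname{Re}x+o(|x|)\big).$$

Now expand $F^l=\sum F_{ij}c_1^ic_2^j$ on the complete Reinhardt domain $D$. For large $s$ with $\arg s=\theta_l\pm\pi/8$, consider the torus $|c_1e^s|=|c_2e^{-s}|=1/2$. For $c$ on this torus we may evaluate the first integral $F$ at time $s$. By (11), the regime (13) applies there uniformly. Cauchy's inequality gives
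$$|F_{ij}|\le2^{i+j}\exp\big((i-j-\epsilon)\operatorname{Re}s+o(|s|)\big).$$
On the two rays, $\operatorname{Re}s/|s|$ is a nonzero constant, with opposite signs. So $F_{ij}=0$ unless $i-j=\epsilon$. ∎

## 5. The ten graphs

**Proposition 7.** *For each saddle-node there are indices $k=k(l)$, with the increments stated in Theorem A, such that:*

- *$\Lambda\doteq y_k^{\pm1}$, or $\Lambda\doteq y_k^{\pm2}$ for $D_8$;*
- *$y_{k+1}$ is a product as in Proposition 6, of weight $\pm1$.*

*Every function in the sequence $(y_k)$ occurs as $y_{k(l)}$ for some saddle-node and some $l$.*

*Proof.* The graphs are read from Table 3. They are symmetric about the real axis, and $\phi^2$ is monotone along $\Gamma$ between its critical points and poles. We label faces at $\arg x=\theta_l$, where $x^2<0$.

**Rows I, IIa, IVa, Va.** There is one node, where $\phi=\pm1/2$. Along the real axis $\phi^2$ has a local maximum there. Along the two non-real edges at the node it increases, so these edges go to $\infty$. The two real edges end as follows:

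- I: at a trivalent vertex and at $\infty$;
- IIa: at two trivalent vertices;
- IVa: at a trivalent vertex and at the Fuchsian point $0$;
- Va: at the Fuchsian points $\pm1$.

The Fuchsian points are univalent. The other edges at trivalent vertices go to $\infty$.

For some $j$, the corners at the node carry, counterclockwise and up to constants,
$$\psi_j,\quad\psi_{j+1},\quad\chi_j,\quad\chi_{j+1}.$$
To see this in the first three rows, let $\psi_{j+2}$ belong to the face beyond a trivalent vertex. In IVa, work in the plane cut along $(-\infty,0]$.

In Va, $t$ is real. Write $\arg t=(j+1)\pi$, and continue solutions to the node through the lower half-plane. Starting from the lower left, the corners carry $\psi_j,\ \psi_{j+1},\ M_+\psi_{j+1},\ M_+\psi_{j+2}$, as claimed.

The edge brackets are $1,\ m_{j+1,j},\ 1,\ -m_{j,j+1}$. Take $k=2j+1$. Then $\Lambda\doteq y_k^{\pm1}$. The function $y_{k+1}=m_{j+1,j+1}$ is the bracket of two opposite corners, so it has weight $\pm1$.

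**Rows IIb, IVb, Vb.** There are two real nodes $v_-<v_+$, with $\phi(v_+)-\phi(v_-)=\pm1/2$. The graph is the real axis together with, through each non-Fuchsian node, a transversal curve with both ends at $\infty$.

Let the face below $[v_-,v_+]$ carry $\psi_j$. In Vb this means $\arg t=\pi/2+j\pi$. Seen across this segment, the face above carries $\chi_j$. So the bracket across the segment is $m_{jj}$. All other edges go to $\infty$. Take $k=2j$. Then $\Lambda\doteq y_k^{\pm1}$ at either node.

Let $\phi_{\rm up}$ be the branch on the face above the segment. Consider the two factors of $y_{k+1}=m_{j+1,j}\,m_{j,j+1}$.

- The factor $m_{j+1,j}$ equals $[\psi_{j+1},\psi_{j+3}]$ in IIb and IVb, and $[\psi_{j+1},M_+\psi_{j+1}]$ in Vb. It is a bracket at $v_+$, and both corners carry the branch $\phi_{\rm up}$.
- The factor $m_{j,j+1}$ equals $[\psi_j,\psi_{j+4}]$ in IIb, $\nu_j[\psi_j,M\psi_j]$ in IVb, and $\nu_j[\psi_j,M_+M\psi_j]$ in Vb. It is a bracket at $v_-$, and both corners carry the branch $-\phi_{\rm up}$.

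The total weight is $2\phi_{\rm up}(v_+)-2\phi_{\rm up}(v_-)=\pm1$.

In these seven rows, replacing $l$ by $l+1$ replaces $j$ by $j+1$. Indeed, $\arg\rho$ increases by $\pi\alpha/\beta=2\pi/n$ for I, II, IV, and $\arg t$ increases by $\pi$ for V. So all $k$ occur for II, IV and V. For I all odd $k$ occur, and $y_{2j}=y_{2j+5}$.

**Rows $D_6,D_7,D_8$.** The graph contains $(0,\infty)$ and a simple closed curve around $0$ through $\zeta_*=1$. For $D_6$ and $D_8$ this curve is the unit circle. For $D_7$ it passes through $-1/2$. The rest of the graph is $(-\infty,0)$ for $D_6$, is $[-1/2,0)$ for $D_7$, and is empty for $D_8$.

At $\zeta_*$, the lower and upper outer corners carry $\psi_i,\psi_{i+1}$, and the lower and upper inner corners carry $\chi_j,\chi_{j+1}$. The indices are determined by
$$\arg(t\rho)=(2i+1)\pi/n,\qquad\arg\rho=(2j+1)\pi/n'.$$
Hence $\Lambda\doteq(m_{ij}m_{i+1,j+1})^{\pm1}$. We now use (6).

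- For $D_8$, take $k=i-j=\arg t/2\pi$. Then $y_{k+1}=m_{i+1,j}$ is a bracket of opposite corners at $\zeta_*$, where $\phi=\pm1/2$. Its weight is $\pm1$.
- For $D_7$, take $k=2i-j=\arg t/\pi-1/2$. Then $y_{k+1}\doteq m_{i+1,j}\,m_{i+1,j+1}$ is such a bracket times a bracket across an edge. Its weight is $\pm1$.
- For $D_6$, take $k=i-j=\arg t/\pi$. Then $y_{k+1}\doteq m_{i+1,j}\,m_{i+2,j+1}$. The factors are brackets of opposite corners at $1$ and at $-1$, and they carry opposite branches. The weight is $\pm2(\phi(1)-\phi(-1))=\pm1$.

Replacing $l$ by $l+1$ increases $\arg t$ by $\pi/\beta$, which gives the stated increments. For every integer $k$, on the corresponding ray $\arg t$, some determination of $\rho$ has $x^2<0$. It is the negative one for $D_8$ and an imaginary one for $D_6,D_7$. So all $k$ occur. ∎

## 6. Proof of Theorem A

Fix a saddle-node and $l$, and put $k=k(l)$.

**Coordinates, statements 1 and 4.** Since $y_k$ is a first integral, Propositions 5 and 7 give $y_k^l=re^{\pm2\pi ih}$ with $r\ne0$. For $D_8$ they give $re^{\pm\pi ih}$. Every member of the sequence occurs in this way, so no $y_k$ is constant on $\mathcal P$. As $\mathcal P$ is connected, none is constant in any chart.

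Propositions 6 and 7, together with (2), give
$$y^l_{k\pm1}(T_\lambda c)=\lambda^{\pm\epsilon}\,y^l_{k\pm1}(c),\qquad\epsilon\in\{1,-1\}.\tag{15}$$
Both functions vanish at $c=0$, so $E_k(r)=0$. This proves statement 1.

By (15), $y^l_{k+1}$ is $c_1$ or $c_2$ times a nonzero function of $h$. With (12) this proves statement 4. In particular $y_k$ and $y_{k+1}$ are algebraically independent. Since $\mathcal S$ is an irreducible surface, the pull-back $\mathbb C[\mathcal S]\to\mathcal A$ is an isomorphism. By Lemma 2, $(y_k,y_{k+1})$ is a birational coordinate system.

Equation (15) also proves statement 2, apart from the value of $\epsilon$.

**Statement 3 and the value of $\epsilon$.** Take a generic $c$ in the unit bidisc and apply Lemma 3. There $\lambda\to\infty$ if $l$ is even, and $\lambda\to0$ if $l$ is odd.

Suppose first that the equation is not $D_7$. In chart $l+1$, the function $y_{k+2}$ is torus invariant and $y_{k+1}$ has some weight $\epsilon'=\pm1$. Lemma 3, applied to $y_{k+1}$ and to $y_{k+2}=E_{k+1}(y_{k+1})/y_k$, gives
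$$\lambda^\epsilon y^l_{k+1}(c)=\lambda^{\epsilon'}y^{l+1}_{k+1}(c'),\qquad\frac{E_{k+1}\big(\lambda^\epsilon y^l_{k+1}(c)\big)}{y^l_k(c)}=y^{l+1}_{k+2}(c').$$
The first identity forces $\epsilon'=\epsilon$ and $y_{k+1}^{l+1}=y^l_{k+1}$.

The right side of the second identity is bounded, and $E_{k+1}$ is not constant. So $\lambda^\epsilon\to0$, which means $\epsilon=(-1)^{l+1}$. In the limit we get $y^{l+1}_{k+2}=E_{k+1}(0)/y^l_k$. By (2),
$$y^{l+1}_k=y_k^l\,\frac{E_{k+1}(y^l_{k+1})}{E_{k+1}(0)},$$
as required.

For $D_7$, the function $y_{k+3}$ is invariant in chart $l+1$, and $y_{k+2}$ has weight $\epsilon'=\pm1$. Lemma 3 gives
$$E_{k+1}\big(\lambda^\epsilon y^l_{k+1}(c)\big)/y^l_k(c)=\lambda^{\epsilon'}y^{l+1}_{k+2}(c').$$
Since $E_{k+1}$ is quadratic, $\lambda^\epsilon\to\infty$ is impossible. So again $\epsilon=(-1)^{l+1}$. Since $E_{k+1}$ has a simple zero at $0$, we get $\epsilon'=\epsilon$ and
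$$y^{l+1}_{k+2}=E'_{k+1}(0)\,y^l_{k+1}/y_k^l.$$
Applying Lemma 3 to $y_{k+3}=E_{k+2}(y_{k+2})/y_{k+1}$ gives
$$y^{l+1}_{k+3}=E'_{k+2}(0)E'_{k+1}(0)/y^l_k=1/y^l_k.$$
This is the stated formula. It is an invertible monomial map between two birational charts, so it is birational.

**Statement 5.** The substitution $t\mapsto e^{2\pi i}t$ leaves the $\psi_j$ unchanged for I, II, IV. For the other equations it replaces $\psi_j$ by a constant multiple of $\psi_{j-n}$. So it permutes the balanced products up to constants, and the monodromy is an automorphism of $\mathcal A$.

The formal monodromy is defined after a number of turns in $t$ that restores the Boutroux coordinates. Suppose $x$ then makes $m$ turns. By uniqueness, $\Phi_{l+2m}=\Phi_l$. So charts $l$ and $l+2m$ differ only by the deck transformation of $\mathcal P$ and by the formal monodromy $T_\lambda$, where
$$\lambda=(-1)^me^{2\pi im(a_0+\gamma'(0)h)}.$$
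The formal monodromy is therefore, up to inverses, a composite of $2m$ Stokes maps and a power of the monodromy. Hence it is birational. ∎

## 7. Proof of Theorem B

Let $Z_k$ be the Hamiltonian vector field of $\log y_k$ on the fibres $t=\mathrm{const}$. It is meromorphic on $\mathcal P$. By Theorem A and Proposition 7, each $Z_k$ is a constant multiple of the generator of an exponential torus.

**Statement 1.** Put $\mathsf u=\log y_0$ and $\mathsf v=\log y_1$. Their Poisson bracket is a nonzero constant. By (2), the Lie algebra generated by $\log y_{-1},\dots,\log y_2$ contains
$$f(\mathsf u)=\log E_0(e^{\mathsf u}),\qquad g(\mathsf v)=\log E_1(e^{\mathsf v}).$$
Brackets with $\mathsf v$ and $\mathsf u$ give all derivatives of $f$ and $g$. Brackets between these give all products $f^{(i)}(\mathsf u)\,g^{(j)}(\mathsf v)$ with $i,j\ge1$.

Each $E_k$ has a nonzero root, so $f'$ has a pole. The functions $f',f'',\dots$ then have poles of different orders and are linearly independent. Their Wronskians are nonzero at a generic point, so there their jets span all jets of any given order in $\mathsf u$. The same holds for $g$. The products therefore span all jets of any given order in $(\mathsf u,\mathsf v)$. ∎

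For statement 2, let $J$ be the space of pairs $(t,j^Ng)$, where $j^Ng$ is the $N$-jet at $0$ of a map $g$ from $(\mathbb C^3,0)$ to the fibre over $t$. The fields $X$ and $Z_k$ prolong to this jet space by composition with their flows.

**Lemma 8.** *Every rational first integral $F$ of $X$ on $J$ satisfies $Z_kF=0$ for all $k$.*

*Proof.* Choose a saddle-node and $l$ with $y_{k(l)}=y_k$. Choose $m$ so that $t$ and $\rho$ are constant multiples of integer powers of $\eta=x^{-1/m}$. Write $F=F_1/F_2$, where $F_1,F_2$ are polynomials in $\eta$ and the Taylor coefficients of $w\circ g$. Let $\mathcal O$ be the ring of formal power series in these variables, with maximal ideal $\mathfrak m$.

Let $\mathcal X$ be the derivation of $\mathcal O$ that prolongs (7). Let $\hat Z$ prolong the pull-back of $u_1\partial_{u_1}-u_2\partial_{u_2}$ by $\hat\Phi$. The prolongation of $\hat\Phi$ is an automorphism of $\mathcal O$. In the resulting coordinates $\hat Z$ is diagonal. By (9), $\mathcal X-\hat Z$ commutes with $\hat Z$ and raises the $\mathfrak m$-adic order.

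So on each quotient $\mathcal O/\mathfrak m^j$, the operator $\hat Z$ is the semisimple part of $\mathcal X$, and hence a polynomial in $\mathcal X$. Since $\mathcal XF=0$, we have $F_2\,\mathcal X^iF_1=F_1\,\mathcal X^iF_2$ for all $i\geq0$. Therefore
$$F_2\,\hat ZF_1-F_1\,\hat ZF_2=0.\tag{16}$$

By (12), $\hat Z$ prolongs the Hamiltonian field, for $dw_1\wedge dw_2$, of the product of the two components of $\hat\Phi$. By Bittmann's theorem, the Taylor coefficients in $w$ of this field are 1-summable. Their sums are the coefficients of the torus generator in sector $l$.

In (16), take the coefficient of a monomial in the jet variables, and separate the powers of $\eta$ modulo $m$. This gives finite linear relations over $\mathbb C[1/x]$ among these summable series. Summation preserves such relations. So $Z_kF=0$ over an open subset of $\mathcal P$, and hence everywhere by analytic continuation. ∎

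**Statement 2.** The groupoid $\mathrm{Gal}(X)$ consists of the formal maps that preserve all rational first integrals of the prolongations of $X$ to the frame bundles [CD]. We must show that $\mathrm{Vol}$ preserves each such first integral $F$.

A frame $g$, mapping $(\mathbb C^3,0)$ to the $(t,q,p)$-space, can be written uniquely as $g=\exp(\delta X)\circ g_0$. Here $\delta=t\circ g-t(g(0))$, and $g_0$ takes values in the fibre through $g(0)$. On $N$-jets this change of coordinates is birational.

The flow of $X$ fixes $\delta$ and acts on $g_0$ by composition. So for generic fixed $j^N\delta$, the function $F$ is a rational first integral on $J$. By Lemma 8 it is annihilated by the Lie algebra generated by the $Z_k$. By statement 1 it is annihilated by all Hamiltonian vector fields of the fibres.

An element of $\mathrm{Vol}$ fixes $\delta$ and acts on $g_0$ by an area-preserving map between two fibres. The $N$-jets of such maps with a given source form a connected manifold. Its tangent spaces are spanned by $X$ and the Hamiltonian fields of the fibres. So $F$ is constant on the orbits of $\mathrm{Vol}$ where it is defined. Hence $\mathrm{Vol}\subset\mathrm{Gal}(X)$, and the two are equal. ∎
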